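\documentclass[11pt]{article}
\usepackage[margin=26mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\m}{\mathfrak m}
\newcommand{\vs}{\varsigma}
\newcommand{\eps}{\varepsilon}
\title{H\"older continuity of the gradient across facets for very singular elliptic equations involving the one-Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that weak solutions of $-b\Delta_1u-\Delta_pu=f\in L^q$, $q>n$, have locally H\"older continuous gradients, for every $n\ge2$ and $1<p<\infty$. The same holds when $\Delta_1$ is replaced by the operator of any uniformly elliptic anisotropy of class $C^{1,1}$. For smooth anisotropies that are not uniformly elliptic, solutions are known to be $C^1$, and we show that in high dimensions they may belong to no class $C^{1,\alpha}$.
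\end{abstract}

\section{Introduction}
We study the interior regularity of weak solutions to
\begin{equation}\label{model}
-b\Delta_1u-\Delta_pu=f\quad\text{in }\Omega\subset\R^n,
\end{equation}
where $n\ge2$, $b>0$, $1<p<\infty$ and $\Delta_su=\dv(|\nabla u|^{s-2}\nabla u)$. The equation describes the flow of a Bingham fluid in a pipe when $p=2$, and arises for crystal surfaces when $p=3$; see \cite{T1} for these models.

For $b=0$ it is classical that $\nabla u$ is H\"older continuous. For $b>0$ the ellipticity ratio is of order $1+b|\nabla u|^{1-p}$, which is unbounded near the facet $\{\nabla u=0\}$. Giga and Tsubouchi \cite{GT} proved that convex solutions are $C^1$, and Tsubouchi \cite{T1} removed the convexity assumption. H\"older continuity of the gradient is stated as an open problem in \cite[Section 1.1]{T3}. We solve this problem for \eqref{model}.

\subsection{The main result and the method}
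\begin{theorem}\label{thm:model}
Let $u$ be a weak solution to \eqref{model} with $f\in L^q(\Omega)$, $n<q\le\infty$. Then $u\in C^{1,\alpha}_{\rm loc}(\Omega)$ for some $\alpha=\alpha(n,p,q)>0$.
\end{theorem}

Where $|\nabla u|$ is comparable to a small number $\mu$, diffusion across the level sets is weaker than diffusion along them by the factor $\delta^2=\mu^{p-1}$. We therefore replace balls by the curved layers
\[\{x:\ |x-x_0|<r,\ |u(x)-u(x_0)|<\mu\delta r\}.\]
Suppose that $f=0$ and $|\nabla u|\le\mu$ in such a layer. We show that in a smaller layer either this bound improves by a fixed factor, or $\nabla u$ satisfies a H\"older estimate. The constants do not depend on $\delta$. Since the layer contains a ball of radius $\delta r$, iteration gives a power rate.

The difficulty is that a layer may have several sheets, may contain thick facets, and may be curved on a scale much larger than $\delta r$. We exclude the first two phenomena when the bound $\mu$ is almost attained. To do so we trap the level sets between Lipschitz graphs that are almost sub- and supersolutions of the minimal surface equation.

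\subsection{Relation to earlier work}
The proof in \cite{T1}, and its extensions to systems and parabolic equations \cite{T2,T3}, follow the truncation method developed for very degenerate equations in \cite{BDGP}; see also \cite{CF}. They give H\"older estimates on $\{|\nabla u|>\mu\}$ with an exponent that degenerates as $\mu\to0$. We use the $C^1$ theorem of \cite{T1}, but only qualitatively.

Several of our tools adapt known ideas. Letting the geometry depend on the size of the gradient is DiBenedetto's intrinsic scaling \cite{DB}. Running De Giorgi--Moser arguments on a hypersurface goes back to work on minimal surfaces such as \cite{BG}. Lemma \ref{lem:pert} is a small perturbation theorem in the spirit of Savin \cite{S}. Lemma \ref{lem:sep} uses a strong maximum principle of the type in \cite{SW}, and Lemma \ref{lem:order} replaces De Giorgi's regularity theorem for flat minimal boundaries. The barrier in Section \ref{sec:ex} modifies Mooney's singular minimizer \cite{M} and is motivated by the foliations of Mooney and Yang \cite{MY}.

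\subsection{Notation and general results}
We write $x=(x',x_n)$ and $e=e_n$. Balls in $\R^n$ are denoted by $B_r$ and balls in $\R^{n-1}$ by $D_r$. The matrix $P_z$ is the orthogonal projection onto $z^\perp$. We consider
\begin{equation}\label{gen}
-\dv\big(\nabla E_1(\nabla u)+\nabla E_p(\nabla u)\big)=f .
\end{equation}
Here $E_1$ is convex and positively one-homogeneous, $E_p\in C^1(\R^n)$, and both belong to $C^{1,1}_{\rm loc}(\R^n\setminus\{0\})$. We assume that, for a.e.\ $z$,
\begin{gather}
\lambda|z|^{-1}P_z\le\nabla^2E_1(z)\le\Lambda|z|^{-1}P_z,\label{H1}\\
|\nabla E_p(z)|\le\Lambda|z|^{p-1},\qquad\lambda|z|^{p-2}I\le\nabla^2E_p(z)\le\Lambda|z|^{p-2}I,\label{Hp}
\end{gather}
with $0<\lambda\le\Lambda$. As in \cite{T1}, a function $u\in W^{1,p}(\Omega)$ is a \emph{weak solution} if $-\dv(Z+\nabla E_p(\nabla u))=f$ for some field $Z$ with $Z\in\partial E_1(\nabla u)$ a.e. A weak solution locally minimizes $\int(E(\nabla u)-fu)$, where $E=E_1+E_p$.

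\begin{theorem}\label{thm:main}
Assume \eqref{H1}--\eqref{Hp}, and let $u$ be a weak solution to \eqref{gen} with $f\in L^q(\Omega)$, $n<q\le\infty$. Then $u\in C^{1,\alpha}_{\rm loc}(\Omega)$ with $\alpha=\alpha(n,p,q,\lambda,\Lambda)>0$. The $C^\alpha$ norm of $\nabla u$ on $\Omega'\Subset\Omega$ is bounded in terms of these parameters, $\|f\|_{L^q}$, $\|\nabla u\|_{L^p}$ and $\operatorname{dist}(\Omega',\partial\Omega)$.
\end{theorem}

Theorem \ref{thm:model} follows, since multiplying $u$ by a constant reduces it to $b=1$. Unlike \cite[Theorem 1.3]{T1}, Theorem \ref{thm:main} needs no continuity of the Hessians. It does require the lower bound in \eqref{H1}, which \cite{T1} does not. This hypothesis cannot be dropped.

\begin{theorem}\label{thm:counter}
There is $n_0$ with the following property. For $n\ge n_0$, $1<p<\infty$ and $E_p=|z|^p/p$, there are a norm $E_1\in C^\infty(\R^n\setminus\{0\})$, a function $f\in L^\infty(B_1)$ and a weak solution to \eqref{gen} that is not $C^{1,\alpha}$ near the origin for any $\alpha>0$.
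\end{theorem}

These densities satisfy all the assumptions of \cite{T1}. We do not determine the least $n_0$, nor the best exponent in Theorem \ref{thm:model}. The radial solution in \cite[Section 1.1]{T3} gives the upper bound $\min\{1,1/(p-1)\}$ for that exponent, but this bound is not sharp in general.

\begin{proposition}\label{prop:astroid}
The equation $\Delta_1u+\Delta u=0$ has a weak solution in $\R^2$ that is not in $C^{1,\alpha}_{\rm loc}$ for any $\alpha>2/3$.
\end{proposition}

\subsection{Plan of the paper}
Section \ref{sec:red} derives Theorem \ref{thm:main} from Proposition \ref{prop:key}, which is proved in Sections \ref{sec:pert} and \ref{sec:level}. Section \ref{sec:ex} contains the examples. The appendix collects standard estimates.

\section{Rescaling and the proof of Theorem \ref{thm:main}}\label{sec:red}
A constant is \emph{universal} if it depends only on $n,p,\lambda,\Lambda$. We write $A\simeq B$ for two-sided bounds with universal constants.

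\subsection{Preliminaries and the key proposition}
We may assume $E_p(0)=0$. Since $E_1-\lambda|z|$ is convex and one-homogeneous,
\begin{equation}\label{tilt}
E_1(z)-\nabla E_1(\nu)\cdot z\ge\lambda(|z|-\nu\cdot z)\qquad(|\nu|=1).
\end{equation}
Subtracting the linear function $\frac12(\nabla E_1(e)+\nabla E_1(-e))\cdot z$ from $E_1$ does not change the equation. So in any orthonormal frame we may assume
\begin{equation}\label{norm}
E_1(e)=E_1(-e),\qquad E_1(z)\ge\lambda|z|,\qquad|\nabla E_1|\le C .
\end{equation}

We call the densities \emph{smooth} if they are $C^\infty$ off the origin and $|z|^{3-p}|\nabla^3E_p|$ is bounded. This bound will not enter any estimate. For smooth densities, local minimizers of $\int E(\nabla u)$ are weak solutions and are of class $C^1$ \cite[Section 2.6 and Theorem 1.3]{T1}. By classical theory they are $C^\infty$ in the open set $\{\nabla u\ne0\}$.

If $u$ solves \eqref{gen} with $f=0$, then $(u(x_1+rx)-u(x_1))/(\mu r)$ solves an equation of the form
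\begin{equation}\label{res}
\dv\sigma=0,\qquad\sigma=Z+\eps\nabla E_p(\nabla u),\qquad Z\in\partial E_1(\nabla u),
\end{equation}
with $\eps=\mu^{p-1}$. The new density $\mu^{-p}E_p(\mu z)$ again satisfies \eqref{Hp}. For a solution of \eqref{res} we set
\[\delta=\min\{1,\sqrt\eps\},\qquad Q_r=\{x\in B_r:|u(x)|<\delta r\},\qquad\pi(x)=(x',u(x)/\delta).\]
The density $\mathcal E=(E_1+\eps E_p)/\max\{1,\eps\}$ satisfies
\begin{equation}\label{struct}
\nabla^2\mathcal E(z)\simeq P_z+\delta^2I\qquad(1/2\le|z|\le2).
\end{equation}

\begin{proposition}\label{prop:key}
There are universal $\eps_0,\eta,c_0,\gamma\in(0,1/2)$ and $C$ with the following property. Let $u$ solve \eqref{res} in $B_8$ with smooth densities, $u(0)=0$ and $|\nabla u(0)|\ge1-\eta$. Assume one of the following:
\begin{enumerate}
\item[\rm(a)] $\eps>\eps_0$ and $|\nabla u|\le1$ in $B_8$;
\item[\rm(b)] $\eps\le\eps_0$, $|\nabla u|\le1$ in $Q_8$, and $\eps|\nabla u|^{p-1}\le\eps_0$ in $B_8$.
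\end{enumerate}
Then $|\nabla u(x)-\nabla u(y)|\le C(|x-y|/\delta)^\gamma$ for all $x,y\in Q_{c_0}$.
\end{proposition}

\subsection{The homogeneous equation}
\begin{proposition}\label{prop:hom}
Assume \eqref{H1}--\eqref{Hp}. There is a universal $\alpha_0>0$ such that every minimizer $v$ of $\int_{B_r}E(\nabla v)$ for its own boundary values satisfies
\[\sup_{B_{r/2}}|\nabla v|+r^{\alpha_0}[\nabla v]_{C^{\alpha_0}(B_{r/4})}\le C\Big(1+\fint_{B_r}|\nabla v|^p\Big)^{1/p}.\]
\end{proposition}
\begin{proof}
Let $r=1$. Average $E_1(Rz)$ and $s^{-p}E_p(sRz)$ against smooth approximate identities on $(0,\infty)\times SO(n)\ni(s,R)$. This gives smooth densities that satisfy \eqref{H1}--\eqref{Hp} and differ from the original ones by $o(1)(1+|z|^p)$. The corresponding minimizers converge weakly to $v$, by strict convexity. So we may assume that the densities are smooth.

In $\{|\nabla v|>1\}$ the matrix $a=|\nabla v|^{2-p}\nabla^2E(\nabla v)$ is uniformly elliptic, and differentiating the equation gives $\dv(a\nabla|\nabla v|^p)\ge0$. The local maximum principle for $(|\nabla v|^p-2)_+$ yields $|\nabla v|\le M:=C(1+\fint|\nabla v|^p)^{1/p}$ in $B_{1/2}$, where $M\ge1$.

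Fix $x_0\in B_{1/4}$. Put $\tau=c_0\sqrt{\eps_0}/32$, $r_i=\tau^i/4$ and $\mu_i=(1-\eta)^iM$. If $\mu_i^{p-1}>\eps_0$, let $\rho_i=r_i$ and $U_i=B_{r_i}(x_0)$. Otherwise let
\[\rho_i=\mu_i^{(p-1)/2}r_i,\qquad U_i=\{x\in B_{r_i}(x_0):|v(x)-v(x_0)|<\mu_i\rho_i\}.\]
Then $\rho_{i+1}\ge c\rho_i$ with $c$ universal. Hence $\mu_i\le CM\rho_i^{\alpha_0}$ for a universal $\alpha_0\in(0,\gamma]$.

Suppose that $|\nabla v|\le\mu_l$ in $U_l$ for all $l\le i$; this holds for $i=0$. Following rays from $x_0$ shows that $B_{\rho_i}(x_0)\subset U_i$. Let $U_i'=B_{r_{i+1}}(x_0)$ if $\mu_i^{p-1}>\eps_0$, and $U_i'=U_{i+1}$ otherwise. If $|\nabla v|\le\mu_{i+1}$ in $U_i'$, we pass to $i+1$.

If not, choose $x_1\in U_i'$ with $|\nabla v(x_1)|>(1-\eta)\mu_i$, and rescale about $x_1$ with $\mu=\mu_i$ and $r=r_i/16$. Proposition \ref{prop:key} applies. In case (b), its last hypothesis holds because the first index $l$ with $\mu_l^{p-1}\le\eps_0$ gave $|\nabla v|\le\mu_l$ in the whole ball $B_{r_l}(x_0)$. By the choice of $\tau$, the rescaled $Q_{c_0}$ contains $U_i'$, and $U_i'\supset B_{c\rho_i}(x_0)$. Therefore
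\[|\nabla v(x)-\nabla v(x_0)|\le C\mu_i(|x-x_0|/\rho_i)^\gamma\qquad\text{in }B_{\rho_i}(x_0),\]
and we stop. Whether or not the procedure stops, we obtain $|\nabla v(x)-\nabla v(x_0)|\le CM|x-x_0|^{\alpha_0}$.
\end{proof}

\subsection{Proof of the main theorem}
Let $B_r\Subset\Omega$, and let $v$ minimize $\int_{B_r}E(\nabla v)$ with $v=u$ on $\partial B_r$. By minimality, \eqref{Hp} and the Sobolev inequality in $W_0^{1,1}$,
\[\int_{B_r}(|\nabla u|+|\nabla v|)^{p-2}|\nabla(u-v)|^2\le C\int_{B_r}f(u-v)\le Cr^{1-n/q}\|f\|_{L^q}\int_{B_r}|\nabla(u-v)|.\]
Put $\phi(r)=1+(\fint_{B_r}|\nabla u|^p)^{1/p}$ and $d=(\fint_{B_r}|\nabla(u-v)|^p)^{1/p}$. For $p\ge2$ we get $d^{p-1}\le Cr^{1-n/q}$. For $p<2$, H\"older's inequality gives $d\le Cr^{1-n/q}(\phi(r)+d)^{2-p}$. In both cases $d\le Cr^{\gamma_1}\phi(r)$ for small $r$, with $\gamma_1=(1-n/q)\min\{1,1/(p-1)\}$.

For $\rho\le r/4$, Proposition \ref{prop:hom} now gives
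\begin{gather*}
\phi(\rho)\le C\big(1+(r/\rho)^{n/p}r^{\gamma_1}\big)\phi(r),\\
\fint_{B_\rho}|\nabla u-(\nabla u)_{B_\rho}|\le C\big((\rho/r)^{\alpha_0}+(r/\rho)^{n/p}r^{\gamma_1}\big)\phi(r).
\end{gather*}
Iterating the first inequality with a small fixed ratio $\rho/r$ shows that $\phi(r)\le C_\kappa r^{-\kappa}$ for every $\kappa>0$. In the second we take $\rho=r^{1+s}$ with $s=\gamma_1/(\alpha_0+n/p)$. Campanato's criterion then proves Theorem \ref{thm:main} for every $\alpha<s\alpha_0/(1+s)$. \qed

\section{A small perturbation lemma in thin layers}\label{sec:pert}
In this section and the next, the densities are smooth. Near a point where $\partial_nu>0$, define $h$ by $u(x',h(x',s))=\delta s$. Changing variables in the energy shows that $\dv\nabla\mathcal L(\nabla h)=0$, where
\[\mathcal L(\xi,\tau)=\frac\tau\delta\,\mathcal E(z),\qquad z=\frac\delta\tau(-\xi,1).\]
The second derivative of $\mathcal L$ in the direction $(\dot\xi,\dot\tau)$ equals $z_n\nabla^2\mathcal E(z)w\cdot w$ with $w=(\dot\xi,0)+\dot\tau z/\delta$. By \eqref{struct},
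\[\nabla^2\mathcal L\simeq I\quad\text{on }\mathcal G_{1/4},\qquad\text{where }\mathcal G_\kappa=\{(\xi,\tau):|\xi|\le\kappa,\ |\tau-\delta|\le\kappa\delta\}.\]

\begin{lemma}\label{lem:pert}
There are universal $\theta_0,\gamma,C$ with the following property. Let $k$ be $\frac1{40}$-Lipschitz and let $S=\{|x'|\le1,\ |x_n-k(x')|\le\delta\}$. Suppose that $u$ solves \eqref{res} near $S$ and that $|u-x_n+k(x')|\le\theta_0\delta$ in $S$. Then
\[|\nabla u(x)-\nabla u(y)|\le C(|x-y|/\delta)^\gamma\qquad\text{for }x,y\in S\cap\pi^{-1}(B_{1/8}).\]
\end{lemma}
\begin{proof}
For $X=(x',s)\in B_{1/2}$ and $\frac1{20}\le\kappa\le\frac1{10}$, put $d(X,y)=|y'-x'|+|u(y)-\delta s|$ and
\[K^+_\kappa(X)=\delta s+\max_{y\in S}\big[y_n-u(y)-\kappa d(X,y)\big],\qquad K^-_\kappa(X)=\delta s+\min_{y\in S}\big[y_n-u(y)+\kappa d(X,y)\big].\]
The gradients of these functions lie in $\mathcal G_\kappa$. As $\kappa$ grows, $K_\kappa^+$ decreases and $K_\kappa^-$ increases. Each $X$ equals $\pi(y)$ for some $y\in S$, and every such $y$ satisfies $K^-_\kappa(X)\le y_n\le K^+_\kappa(X)$. By hypothesis, $|K^\pm_\kappa-\delta s-k(x')|\le\theta_0\delta$, and extremal points satisfy $d(X,y)\le80\theta_0\delta$. In particular they are interior to $S$.

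Varying $y_n$ at an extremal point $y$ gives $\partial_nu(y)\ge1/(1+\kappa)$. So the local inverse $h$ is a smooth solution near $\pi(y)$. A translate of $h$ touches $K_\kappa^+$ from below at $X$, or $K_\kappa^-$ from above. Hence $K^+_\kappa$ is a viscosity subsolution and $K^-_\kappa$ a viscosity supersolution for $\mathcal L$. By Lemma \ref{lem:visc}, every difference $K^+_\kappa-K^-_{\kappa'}\ge0$ is a subsolution of a uniformly elliptic linear equation.

Fix $X_0\in B_{1/4}$, and center all balls at $X_0$. Let
\[r_i=2^{-i-2},\qquad\kappa_i=\frac{2-2^{-i}}{20},\qquad m_i=\frac1{\delta r_i}\sup_{B_{r_i}}(K^+_{\kappa_i}-K^-_{\kappa_i}),\]
so that $m_0\le8\theta_0$. Suppose $m_i\le1/16$, and write $K^\pm=K^\pm_{\kappa_{i+1}}$. Let $\mathcal B$ be the set of $X$ for which $K^+$ or $K^-$ has an extremal point $y$ with $\pi(y)\ne X$. At a.e.\ point of $\mathcal B$, the corresponding gradient lies on $\partial\mathcal G_{\kappa_{i+1}}$, and thus at distance at least $c2^{-i}\delta$ from $\mathcal G_{\kappa_i}$. Applying \eqref{cacc} to $K^+-K^-_{\kappa_i}$ and to $K^+_{\kappa_i}-K^-$, we obtain
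\[|\mathcal B\cap B_{7r_i/8}|\le C4^im_i^2r_i^n .\]

Let $(x',s)\in B_{3r_i/4}$ satisfy $K^+>K^-$. There is a unique $s'\in[s-2m_ir_i,s)$ with $K^+(x',s')=K^-(x',s)$, and the map $s\mapsto s'$ is bi-Lipschitz with constant $2$. Outside $\mathcal B$ we have $u(x',K^\pm(x',s))=\delta s$. Since $s\neq s'$, one of the points $(x',s)$ and $(x',s')$ lies in $\mathcal B$. Consequently
\[|\{K^+>K^-\}\cap B_{3r_i/4}|\le C4^im_i^2r_i^n,\]
and \eqref{lmp} gives $m_{i+1}\le C2^im_i^2$. If $\theta_0$ is small, then $m_i\to0$.

Thus $K^+_{1/10}=K^-_{1/10}=:h$ in $B_{1/4}$, and $y_n=h(\pi(y))$ for $y\in S\cap\pi^{-1}(B_{1/4})$. The function $h$ solves $\dv\nabla\mathcal L(\nabla h)=0$ with $\nabla h\in\mathcal G_{1/10}$. The bounded functions $\nabla_{x'}h$ and $\partial_sh/\delta$ solve the linearized equation, so they are $C^\gamma$ in $B_{1/8}$ by the De Giorgi--Nash theorem. Finally, $\nabla u=(-\nabla_{x'}h,1)\delta/\partial_sh$, and $\nabla h\in\mathcal G_{1/10}$ gives $|\pi(x)-\pi(y)|\le C|x-y|/\delta$.
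\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:key} in case {\rm(a)}]
Let $\eps_0$ be given; it is fixed in Section \ref{sec:level}. Rotate so that $\partial_nu(0)\ge1-\eta$. The function $\min\{1-\partial_nu,1/4\}$ is a nonnegative supersolution of a linear equation whose ellipticity depends only on $\eps_0$ and universal constants. By the weak Harnack inequality,
\[\int_{B_2}|\nabla u-e|^2\le2\int_{B_2}(1-\partial_nu)\le C\eta.\]
Since $u$ is Lipschitz, $|u-x_n|\le\theta_0\delta$ in $B_{3/2}$ when $\eta$ is small. Apply Lemma \ref{lem:pert} with $k=0$.
\end{proof}

\section{Geometry of the level sets and the proof of case (b)}\label{sec:level}
Suppose that case (b) fails, with $\gamma$ as in Lemma \ref{lem:pert}. Then there is a sequence of counterexamples, with varying densities, for which $\eps_0,\eta,c_0\to0$ and $C\to\infty$. We suppress the index, pass to subsequences freely, and write $o(1)$ for quantities that tend to zero along the sequence. After a rotation we have \eqref{norm} and $\partial_nu(0)\ge1-\eta$. Moreover $\delta\to0$, and a.e.\ in $B_8$,
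\begin{equation}\label{calib}
|\sigma|\le C,\qquad\sigma\cdot\nabla u\ge E_1(\nabla u),\qquad\sigma\cdot z\le E_1(z)+o(1)|z|\quad\text{for all }z.
\end{equation}
All hypotheses are invariant under $u(x)\mapsto-u(-x)$, and ``by symmetry'' refers to this map. We will show that a rescaling of $u$ satisfies the hypothesis of Lemma \ref{lem:pert}.

\subsection{Most vertical lines cross the layer regularly}
\begin{lemma}\label{lem:col}
There are $G\subset D_2$ with $|D_2\setminus G|=o(1)$ and $g\colon G\to\R$ with $\sup|g|=o(1)$ such that, uniformly for $x'\in G$,
\[u(x',g(x'))=0,\qquad|\nabla u(x',x_n)-e|=o(1)\quad\text{for }|x_n-g(x')|\le2\delta .\]
\end{lemma}
\begin{proof}
On $\mathcal O=Q_8\cap\{\partial_nu>1/2\}$ the map $\pi$ is a local diffeomorphism with Jacobian $\partial_nu/\delta$. Let $d\m=\delta^{-1}\partial_nu\,dx$ on $\mathcal O$, and let
\[D\phi=\Big(\nabla_{x'}\phi-\frac{\partial_n\phi}{\partial_nu}\nabla_{x'}u,\ \frac{\delta\,\partial_n\phi}{\partial_nu}\Big)\]
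be the gradient in the local coordinates $\pi$. With $A=\nabla^2\mathcal E(\nabla u)$ we have, in $\mathcal O$,
\[\dv(A\nabla\partial_nu)=0,\qquad A\nabla\phi\cdot\nabla\phi\simeq|D\phi|^2,\qquad|Dx|+|D(u/\delta)|\le C.\]
So functions of $(x,u/\delta)$ serve as cutoffs for the sets $Q_r$. Testing \eqref{res} with a cutoff times the truncation of $u$ at $\pm7\delta$ gives $\int_{Q_7}|\nabla u|\le C\delta$. Hence $\m(Q_7)\le C$.

\emph{Step 1.} Let $\psi$ be Lipschitz with compact support in $\mathcal O$, and put $\Psi(X)=(\sum_{\pi(x)=X}\psi(x)^2)^{1/2}$. The sum is locally finite, and $|\nabla\Psi|^2\le\sum_{\pi(x)=X}|D\psi|^2$. The area formula and the Faber--Krahn inequality for $\Psi$ give
\begin{equation}\label{FK}
\int\psi^2\,d\m\le C\,|\pi(\{\psi\ne0\})|^{2/n}\int|D\psi|^2\,d\m .
\end{equation}
Fix $\rho\in(0,1/4)$ and let $a=|\pi(Q_\rho\cap\{\partial_nu>1-2\eta\})|$. We claim that $a\ge c(\rho)>0$. Put
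\[l_i=1-\tfrac12(3+2^{-i})\eta,\qquad\rho_i=\tfrac12(1+2^{-i})\rho,\qquad Y_i=\eta^{-2}\int_{Q_{\rho_i}}(\partial_nu-l_i)_+^2\,d\m .\]
Then $Y_0\le C$ and $|\pi(Q_{\rho_i}\cap\{\partial_nu>l_{i+1}\})|\le\min\{a,C4^iY_i\}$. Caccioppoli's inequality and \eqref{FK} yield $Y_{i+1}\le C(\rho)C^ia^{1/n}Y_i^{1+1/n}$. If $a$ were small, then $Y_i\to0$, which contradicts $\partial_nu(0)\ge1-\eta$.

\emph{Step 2.} Let $w=1-\partial_nu+\eta$. Testing its equation with $\zeta^2(w^{-1}-\eta^{-1/2})_+$, for a cutoff $\zeta$, gives $\int_{Q_4\cap\{w<\sqrt\eta\}}|D\log w|^2d\m\le C$. Hence the function
\[\chi=\min\Big\{1,\frac{\log_+(\sqrt\eta/w)}{\log(1/(3\sqrt\eta))}\Big\}\]
satisfies $\int_{Q_4}|D\chi|^2d\m=o(1)$. It equals $1$ where $\partial_nu\ge1-2\eta$. Where $\chi>0$ we have $|\nabla u-e|=o(1)$, and therefore $|Dx_n|=o(1)$.

Let $\omega(x_n)$ be a cutoff equal to $1$ for $|x_n|\le\rho$ and to $0$ for $|x_n|\ge2\rho$. On $D_2\times(-1,1)$, let $\Theta(X)$ be the maximum of $\chi\omega$ over $\pi^{-1}(X)\cap Q_4$, or zero if this set is empty. Then $\int|\nabla\Theta|^2\le\int_{Q_4}|D(\chi\omega)|^2d\m=o(1)$, and $\Theta=1$ on a set of measure at least $c(\rho)$. So $\Theta\to1$ in $W^{1,2}$, and its trace on $\{s=0\}$ tends to $1$ in $L^2$. Thus, for $x'\in D_2$ outside a set of measure $o(1)$, there is $g(x')\in(-2\rho,2\rho)$ with $u=0$ and $\chi>1/2$ at $(x',g(x'))$.

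Also $\int_{Q_4}|\partial_n\chi|\,dx\le\int_{Q_4}|D\chi|\,d\m=o(1)$. After discarding another set of measure $o(1)$, the variation of $\chi$ on the part of the vertical line in $Q_4$ is less than $1/2$. Hence $\chi>0$ for $|x_n-g(x')|\le2\delta$. A diagonal argument in $\rho$ completes the proof.
\end{proof}

\subsection{Separation of the two sides}
Let $N_t=\{u<t\}$, and let $\nu$ be the outer normal on its reduced boundary $\partial^*N_t$; see \cite{Ma} for sets of finite perimeter. Test \eqref{res} with $\zeta(\Theta(u)-c)$, where $c\in\R$ and the nonincreasing functions $\Theta$ tend to the indicator of $(-\infty,t)$. By \eqref{calib} and lower semicontinuity,
\begin{equation}\label{K}
\int_{\partial^*N_t}E_1(\nu)\,\zeta\,d\mathcal H^{n-1}\le\int(\mathbf 1_{N_t}-c)\,\sigma\cdot\nabla\zeta\,dx
\end{equation}
for all compactly supported Lipschitz $\zeta\ge0$. Take $c=0$, and let $\zeta$ approach the indicator of a ball. The isoperimetric inequality shows that $V(\rho)=|N_t\cap B_\rho(y)|$ satisfies $V^{1-1/n}\le CV'$. Therefore
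\begin{equation}\label{dens}
|N_t\cap B_\rho(y)|\ge c\rho^n\qquad\text{if }y\in N_t\text{ and }B_\rho(y)\subset B_8 .
\end{equation}
By symmetry the same holds for $\{u>t\}$.

\begin{lemma}\label{lem:sep}
Along a subsequence there is a fixed $r_1\in(0,1)$ such that, in $\mathcal C=\overline{D_{r_1}}\times[-r_1,r_1]$,
\[u\ge\delta\ \text{ for }x_n\ge o(1),\qquad u\le-\delta\ \text{ for }x_n\le-o(1).\]
\end{lemma}
\begin{proof}
Fix $b\in(0,1)$. Use \eqref{K} with $t=\delta$, $c=1/2$ and $\zeta=\zeta_1(x')\omega(x_n)$. Here $\zeta_1$ is a cutoff between $D_1$ and $D_2$, and $\omega$ equals $1$ on $[-b,b]$ and falls linearly to $0$ at $\pm2b$. By \eqref{norm} and \eqref{calib}, $|\sigma_n|\le E_1(e)+o(1)$. So the right side of \eqref{K} is at most $E_1(e)\int\zeta_1+Cb+o(1)$.

The points of $\{u=\delta\}$ on the segments of Lemma \ref{lem:col} contribute at least $E_1(e)\int\zeta_1-o(1)$ to the left side. Hence the rest of $\partial^*N_\delta$ has area at most $Cb+o(1)$ in $D_1\times(-b,b)$. For a.e.\ $x'\in G$ outside the projection of this rest, the vertical slice of $N_\delta$ has just one jump in $(-b,b)$, and lies below it. It follows that
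\begin{equation}\label{thin}
|N_\delta\cap(D_1\times(0,b))|\le Cb^2+o(1).
\end{equation}

Along a subsequence, $N_\delta\to N$ in $L^1_{\rm loc}$, $\sigma\to\bar\sigma$ weakly$^*$, and $E_1\to\bar E_1$ in $C^1_{\rm loc}(\R^n\setminus\{0\})$. We have $\bar\sigma\cdot z\le\bar E_1(z)$ for all $z$, and \eqref{K} passes to the limit. By \eqref{thin}, the set $N^+=N\cap\{x_n>0\}$ has zero trace on $D_1\times\{0\}$. Multiply $\zeta$ by $\min\{1,(x_n)_+/b\}$ and let $b\to0$. This shows that $N^+$ satisfies \eqref{K} with $c=0$ in $D_1\times(-1,1)$. In particular it satisfies \eqref{dens} at every point of its support.

If this support contained $D_{1/4}\times\{0\}$, then $|N^+\cap(D_1\times(0,b))|\ge cb$ for all small $b$, contrary to \eqref{thin}. So $N^+$ is null in some ball $B_{\rho}((y',0))$ with $|y'|<1/4$ and $\rho<1/4$.

Let $\varphi(x')=a(|x'-y'|^{-l}-2^l)$ for $|x'-y'|\ge\rho/2$, extended smoothly inside. Choose $l$ large, and then $a>0$ so small that $|\nabla\varphi|\le1$ and $\varphi\le\rho/2$. By \eqref{H1}, the Lipschitz field $Y=\nabla\bar E_1(\nabla\varphi,-1)$ has $\dv Y\ge c>0$ for $\rho/2<|x'-y'|<1/2$. Take $\zeta=(\varphi(x')-x_n)_+$, cut off in $\{x_n<0\}$. Since $Y\cdot\nu\le\bar E_1(\nu)$, and $Y\cdot\nabla\zeta=\bar E_1(\nabla\zeta)$ on $N^+$,
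\[c\int_{N^+}\zeta\le\int_{N^+}\zeta\dv Y=\int_{\partial^*N^+}\zeta\,Y\cdot\nu-\int_{N^+}Y\cdot\nabla\zeta\le\int_{N^+}\big(\bar\sigma\cdot\nabla\zeta-\bar E_1(\nabla\zeta)\big)\le0 .\]
As $\varphi(0)>0$, the set $N^+$ is null near the origin. Now \eqref{dens} gives the first assertion, and the second follows by symmetry.
\end{proof}

From now on $\theta\in(0,1/100)$ is fixed and $\vs=\theta\delta$. For $|t|\le\delta/2$, let $\mathcal M_t$ be the set of $x'$ over which the level set overhangs, in the sense that there are $y^\pm\in\mathcal C$ with
\[|(y^\pm)'-x'|\le\vs,\qquad u(y^+)<t<u(y^-),\qquad y^+_n\ge y_n^-+10\vs .\]

\begin{lemma}\label{lem:over}
Let $D_r(x_0')\subset D_{r_1/2}$ with $r\ge100\vs$. Suppose that the part of $\{u=t\}\cap\mathcal C$ over $D_r(x_0')$ lies in $\{|x_n-a|<b\}$, where $b\le r$ and $|a|+2b\le r_1$. Then
\[|\mathcal M_t\cap D_{3r/4}(x'_0)|\le(Cb/r+o(1))\,r^{n-1}.\]
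\end{lemma}
\begin{proof}
Use \eqref{K} with $c=0$ and $\zeta=\zeta_1(x')\omega(x_n-a)$. Here $\omega$ is as above, and $\zeta_1$ is a cutoff between $D_{7r/8}(x_0')$ and $D_r(x'_0)$. Subtract the Gauss--Green formula for the constant field $\nabla E_1(e)$. On $N_t\cap\operatorname{supp}\zeta$ we have $\omega'\ge0$, and $(\sigma-\nabla E_1(e))\cdot e\le o(1)$ everywhere. So \eqref{tilt} gives
\begin{equation}\label{exc}
\int_{\partial^*N_t\cap\mathcal C\cap\{x'\in D_{7r/8}(x_0')\}}|\nu-e|^2\,d\mathcal H^{n-1}\le(Cb/r+o(1))\,r^{n-1}.
\end{equation}

Let $x'\in\mathcal M_t\cap D_{3r/4}(x_0')$. By \eqref{dens}, the sets $A^+=B_\vs(y^+)\cap N_t$ and $A^-=B_\vs(y^-)\setminus N_t$ have measure at least $c\vs^n$. Averaging gives $w\in B_{2\vs}(y^+-y^-)$ with $|A^-\cap(A^+-w)|\ge c\vs^n$. Note that $w_n\ge2|w'|$. For a.e.\ $y$ in this intersection, the segment from $y$ to $y+w$ enters $N_t$ at a point of $\partial^*N_t$ where $\nu\cdot w<0$, and hence $|\nu-e|\ge1/2$. Projecting along $w$ shows that the part of the integral \eqref{exc} over $D_{2\vs}(x')$ is at least $c\vs^{n-1}$. Vitali's covering lemma finishes the proof.
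\end{proof}

\subsection{Envelopes of the level sets}
Let $L(\xi)=E_1(-\xi,1)$, so that $\nabla^2L\simeq I$ for $|\xi|\le1$. Define
\[\beta(s)=\vs^{1/p}\min\{s,\vs\}^{1-1/p}\quad(s\ge0),\qquad\varrho(\xi)=\begin{cases}|\xi|^2/(2\vs),&|\xi|\le\vs,\\|\xi|-\vs/2,&|\xi|>\vs.\end{cases}\]
For $|t|\le\delta/2$, $0<\kappa\le1/40$ and $x'\in D_{r_1/2}$, set
\begin{align*}
k^+_{t,\kappa}(x')&=\max\{y_n+\beta(t-u(y))-\kappa\varrho(y'-x'):\ y\in\mathcal C,\ u(y)\le t\},\\
k^-_{t,\kappa}(x')&=\min\{y_n-\beta(u(y)-t)+\kappa\varrho(y'-x'):\ y\in\mathcal C,\ u(y)\ge t\}.
\end{align*}
Both functions are $\kappa$-Lipschitz and nondecreasing in $t$. As $\kappa$ grows, $k^+$ decreases and $k^-$ increases. In $\mathcal C$, the set $\{u\le t\}$ lies below the graph of $k^+$ and $\{u\ge t\}$ lies above that of $k^-$; in particular $k^-\le k^+$. By Lemma \ref{lem:sep}, $k^\pm=o(1)$ for fixed $\kappa$, and extremal points are interior to $\mathcal C$.

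At a point of differentiability, $\nabla k^+(x')=\kappa\nabla\varrho(y'-x')$ for any maximizer $y$. Hence
\begin{equation}\label{near}
|\nabla k^+(x')|<\kappa\quad\Longrightarrow\quad|y'-x'|<\vs\ \text{ and }\ k^+(x')\le y_n+\vs,
\end{equation}
and symmetrically for $k^-$.

\begin{lemma}\label{lem:env}
Fix $\kappa$. For a.e.\ $t$ the following holds. For a.e.\ $x'$, every extremal point has $u(y)\ne t$. Moreover, with $H=C\delta/\theta$ and $C$ universal,
\[\dv\nabla L(\nabla k^+_{t,\kappa})\ge-H,\qquad\dv\nabla L(\nabla k^-_{t,\kappa})\le H\qquad\text{weakly in }D_{r_1/2}.\]
\end{lemma}
\begin{proof}
By symmetry we treat only $k=k^+_{t,\kappa}$. If a maximizer has $u(y)=t$, then $k^+_{t+s,\kappa}(x')\ge k(x')+\beta(s)$, so the right derivative in $t$ is infinite. By monotonicity and Fubini's theorem, this happens only on a null set of pairs $(x',t)$.

The function $k$ is semiconvex, with $\nabla^2k\ge-I/\vs$. Let $x'$ be a point of twice differentiability whose maximizer has $s:=t-u(y)>0$. Then $s<\vs$. Otherwise raising $y_n$ would increase the value, because $|\nabla u|\le1$ in $Q_8$ and $\beta'(\vs-)<1$. The function
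\[z\mapsto z_n+\beta(t-u(z))-k(z'+x'-y')\]
has a local maximum at $y$. Therefore $\beta'(s)\nabla u(y)=(-\nabla k(x'),1)\ne0$, the solution $u$ is smooth near $y$, and
\[\nabla^2k\ge\beta''\,\nabla u\otimes\nabla u-\beta'\,\nabla^2u,\]
where $\nabla^2k$ is extended by zero in the last row and column. Take the trace against $\nabla^2\mathcal E(\nabla u)/\beta'$. Use the equation, the homogeneity of $E_1$, and $\nabla^2E_1(z)z=0$. This gives
\[(\nabla^2L(\nabla k)+B):\nabla^2k\ge-C\delta^2|\beta''|(\beta')^{-p-1}\ge-C\delta^2/\vs .\]
Here $B$ is the horizontal block of $\delta^2\nabla^2E_p(\nabla u)/\beta'$, so $0\le B\le C\delta^2|\nabla u(y)|^{p-1}I\le C\delta^2I$. Since $\nabla^2k+I/\vs\ge0$,
\[B:\nabla^2k\le C\delta^2\,\nabla^2L(\nabla k):(\nabla^2k+I/\vs).\]
Hence $\nabla^2L(\nabla k):\nabla^2k\ge-C\delta^2/\vs=-C\delta/\theta$ a.e., and Lemma \ref{lem:visc} applies.
\end{proof}

Note that $H=o(1)$. Let $\kappa_i=(2-2^{-i/2})\kappa_0$, where the universal constant $\kappa_0\le1/80$ is chosen below. We call $t$ \emph{admissible} if Lemma \ref{lem:env} holds for all $\kappa_i$ and for $2\kappa_0$. We write $k_t^\pm=k^\pm_{t,2\kappa_0}$.

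\begin{lemma}\label{lem:order}
Far enough along the sequence, $k^+_t\le k^-_t+13\vs$ in $D_{r_1/4}$ for all admissible $t$.
\end{lemma}
\begin{proof}
Fix $x_0'\in D_{r_1/4}$ and center all balls there. Put $\rho_i=2^{-i}r_1/8$, $M_i=\kappa_0^22^{-i/2}\rho_i$ and $k_i^\pm=k^\pm_{t,\kappa_i}$. We prove by induction that
\begin{equation}\label{ind}
k_i^+-k_i^-\le12\vs+M_i\quad\text{in }D_{\rho_i},
\end{equation}
up to the first $i$ with $M_i<\vs$. This implies the lemma. For $i=0$, \eqref{ind} holds because $k_0^\pm=o(1)$.

Assume \eqref{ind} and $M_i\ge\vs$. The functions $k^+_{i+1}-k^-_i$ and $k_i^+-k^-_{i+1}$ lie between $0$ and $13M_i$, and they are subsolutions with right side $-2H$. By \eqref{cacc} and $H=o(1)$, the mean square of their gradients in $D_{7\rho_i/8}$ is at most $C\kappa_0^42^{-i}$. Where $|\nabla k_{i+1}^+|$ or $|\nabla k_{i+1}^-|$ equals $\kappa_{i+1}$, one of these gradients has length at least $\kappa_{i+1}-\kappa_i\ge c\kappa_02^{-i/2}$. So this happens on a set of measure at most $C\kappa_0^2\rho_i^{n-1}$.

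By \eqref{near}, almost every other point at which $V:=k^+_{i+1}-k^-_{i+1}-12\vs$ is positive belongs to $\mathcal M_t$. The level set $\{u=t\}$ lies between the graphs of $k_i^\pm$, so Lemma \ref{lem:over} applies with $r=\rho_i$ and $b=3\kappa_0\rho_i$. Altogether,
\[|\{V>0\}\cap D_{3\rho_i/4}|\le C\kappa_0\rho_i^{n-1}.\]
Now \eqref{lmp} gives $V\le C\kappa_0^{1/2}M_i+CH\rho_i^2$ in $D_{\rho_{i+1}}$. This is at most $M_{i+1}$, for all $i$ at once, if $\kappa_0$ is small and we are far enough along the sequence.
\end{proof}

\subsection{Completion of the proof}
Choose admissible levels $t_+\in(\delta/3,\delta/2)$ and $t_-\in(-\delta/2,-\delta/3)$, and let $W=k^+_{t_+}-k^-_{t_-}\ge0$. We claim that
\begin{equation}\label{width}
W\le t_+-t_-+25\vs\quad\text{in }D_{r_1/32}.
\end{equation}

Since $k^\pm_{t_\pm}=o(1)$, \eqref{cacc} shows that $|\nabla k^\pm_{t_\pm}|<2\kappa_0$ in $D_{r_1/4}$ outside a set of measure $o(1)$. Lemma \ref{lem:over} with $r=r_1/2$ and $b=o(1)$ gives $|\mathcal M_{t_\pm}\cap D_{r_1/4}|=o(1)$. Let $x'\in G$ avoid these sets. By Lemma \ref{lem:col}, $u>t_+$ at $(x',g(x')+t_++\vs)$. Since $x'\notin\mathcal M_{t_+}$, \eqref{near} gives $k^+_{t_+}\le g+t_++12\vs$ at a.e.\ such $x'$. Likewise $k^-_{t_-}\ge g+t_--12\vs$. Thus
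\begin{equation}\label{most}
W\le t_+-t_-+24\vs\quad\text{in }D_{r_1/4}\text{ outside a set of measure }o(1).
\end{equation}

The function $W$ is a subsolution with right side $-2H$. The function $W'=k^-_{t_+}-k^+_{t_-}+13\vs$ is a supersolution with right side $2H$. Lemma \ref{lem:order} and monotonicity in $t$ give $W'\ge0$ and $|W-W'|\le13\vs$. By \eqref{most}, $\inf_{D_{r_1/8}}W'\le C\delta$. The weak Harnack inequality for $W'$, followed by the local maximum principle for $W$, gives $W\le C(r_1)\delta/\theta$ in $D_{r_1/16}$. Now \eqref{lmp} and \eqref{most} yield $W-(t_+-t_-)-24\vs\le o(\delta)$ in $D_{r_1/32}$. This proves \eqref{width}.

Let $k=k^-_{t_-}-t_-$, which is $\frac1{40}$-Lipschitz. For $x'\in D_{r_1/32}$, consider the vertical interval $J=[k^-_{t_-}(x'),k^+_{t_+}(x')]$. We have $u\le t_-$ at its lower end and $u\ge t_+$ at its upper end. The truncation of $u$ at $\pm2\delta$ is $1$-Lipschitz along $J$. So \eqref{width} gives
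\[|u-x_n+k(x')|\le25\theta\delta\quad\text{on }J .\]
Moreover, $J$ contains all points of $\mathcal C$ over $x'$ at which $|u|\le\delta/3$ or $|x_n-k(x')|\le\delta/3$.

The radius $r_1$ was fixed before $\theta$. Put $r_2=r_1/64$ and choose $\theta$ with $25\theta\le\min\{\theta_0,1/2\}\,r_2$. Then Lemma \ref{lem:pert} applies to $u(r_2x)/r_2$. It gives the conclusion of Proposition \ref{prop:key} in $Q_{r_2/16}$, with a constant that is bounded along the subsequence. This contradiction proves case (b). \qed

\section{Limits of the regularity}\label{sec:ex}
\subsection{A slowly growing subsolution}
For $x=(x^1,x^2)\in\R^m\times\R^m$ write $s=|x^1|$, $t=|x^2|$ and $r=|x|$. Call a function \emph{symmetric} if it is invariant under $O(m)\times O(m)$ and under the exchange of the two factors. For an even integer $\ell$ let $\Phi(\xi)=(|\xi^1|^\ell+|\xi^2|^\ell)^{1/\ell}$ and $F=\Phi^2/2$.

\begin{lemma}\label{lem:sub}
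There is $m$ such that, for each $a\in(0,1/2)$ and some $\ell=\ell(a)$, the function $v=(s^2-t^2)r^{a-1}$ satisfies $\dv\nabla F(\nabla v)\ge(s-t)r^{a-2}$ in $\{s>t\}$.
\end{lemma}
\begin{proof}
By homogeneity let $r=1$. The constants below are absolute. We have
\[X:=v_s=s\big((1+a)s^2+(3-a)t^2\big)\ge1/2,\qquad Y:=-v_t=t\big((3-a)s^2+(1+a)t^2\big).\]
The ratio $y=Y/X$ is a function of $\tau=t/s\in(0,1)$, and
\[\frac{1-y}{1+y}=\frac{\omega(\omega^2+a)}{1+a\omega^2},\qquad\omega=\frac{1-\tau}{1+\tau}.\]
Hence $\tau\le y<1$ and $0\le(1-\tau)y'(\tau)\le C(1-y)$. The quotient $\log y/\log\tau$ is positive and has limits $1$ and $a$ at the endpoints. So we can choose $\ell$ with $y^{\ell-1}\le\tau^2$. Put $d=1-y^{\ell-1}\ge1-\tau$.

Let $v''[w]$ denote the second derivative of $v$ in the direction $w$ of the $(s,t)$-plane. Then $\dv\nabla F(\nabla v)=T_1+T_2+T_3$, where
\begin{gather*}
T_1=(X/\Phi)^{2\ell-2}\,v''[(1,-y^{\ell-1})],\qquad T_2=(\ell-1)\Phi^{2-2\ell}(XY)^{\ell-2}\,v''[(Y,X)],\\
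T_3=(m-1)\Phi^{2-\ell}X^{\ell-1}s^{-1}(1-y^{\ell-1}/\tau),
\end{gather*}
and $X^\ell\le\Phi^\ell\le2X^\ell$. Since $v''[(1,-1)]$ vanishes on $\{s=t\}$, we have $|T_1|\le Cd$. Since $v''[(Y,X)]=-X^3y'(1-y\tau)/s$, we have $|T_2|\le C\ell y^{\ell-2}(1-y)\le Cd$. Finally $1-y^{\ell-1}/\tau\ge1-y^{(\ell-1)/2}\ge d/2$, so $T_3\ge c(m-1)d$. For large $m$ the sum is at least $d\ge s-t$.
\end{proof}

The inequality is stable under symmetric perturbations. Let $R$ be symmetric with $|\nabla^2R|+|\nabla^3R|\le C\eps_*$ on the ball of radius $1/2$, and let $\vartheta$ be small. Then $\dv\nabla R(\vartheta\nabla v)$ vanishes on $\{s=t\}$, and its gradient is $O(\eps_*\vartheta r^{a-2})$ for $r<1$. So we can fix a small $\eps_*$, independent of $a$, such that
\begin{equation}\label{subR}
\dv\nabla(F+R)(\vartheta\nabla v)\ge0\quad\text{in }\{s>t,\ r<1\}.
\end{equation}

\subsection{Proof of Theorem \ref{thm:counter}}
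Let $n=n_0=2m+1$. For $j\ge3$ let $a_j=j^{-2}$, and let $\ell_j,\Phi_j,F_j,v_j$ be given by Lemma \ref{lem:sub}.

\emph{The norm.} Given a small $\kappa_j$, choose a smooth convex $\phi_j$ on $[0,\infty)$ such that
\[\phi_j'=0\ \text{ on }[0,\kappa_j],\qquad\phi_j'(\rho)=\rho\ \text{ on }[2\kappa_j,1],\qquad\phi_j(\rho)=2\rho\ \text{ on }[2,\infty),\]
and $|\phi_j^{(l)}|\le C_l\kappa_j^{2-l}$ for $l\ge2$. Then $G_j(z)=|z_n|\phi_j(\Phi_j(z')/|z_n|)$ extends to a norm that is smooth off the origin. Its $C^l$ norm on $\{1/2\le|z|\le2\}$ is at most $C(l,j)\kappa_j^{2-l}$ for $l\ge2$. Put
\[c_j=\kappa_j^j,\qquad E_1=\sum_{j\ge3}c_jG_j,\qquad\mu_j=(\eps_*c_j)^{1/(p-1)}.\]
Start from $\kappa_2=c_2=1/4$. We choose $\kappa_j<\kappa_{j-1}/2$ inductively, so small that
\[\|c_jG_j\|_{C^j}\le2^{-j}\eps_*c_{j-1},\qquad4\kappa_j^{1/2}\le\vartheta_j .\]
The number $\vartheta_j$ is specified below, and it depends only on $j,p,\kappa_{j-1}$. Then $E_1$ is a norm of class $C^\infty(\R^n\setminus\{0\})$.

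For $i<j$, $G_i$ is linear on $B_{\kappa_{j-1}/4}(e)$. Hence, as long as $|\nabla w|<\kappa_{j-1}/4$, the flux of $\mu_j(x_n+w)$ equals $c_j\nabla\hat E(\nabla w)$ plus a constant, where
\[\hat E(z)=c_j^{-1}\sum_{i\ge j}c_iG_i(e+z)+\frac{\eps_*}p|e+z|^p .\]
Modify $\hat E$ outside $B_{1/8}$, keeping it symmetric in $z'$, so that $C_j^{-1}I\le\nabla^2\hat E\le C_jI$ on $\R^n$. Here and below, $C_j$ depends only on $j$ and $p$.

\emph{A solution whose gradient oscillates at a small scale.} Let $h(x')$ solve $\dv\nabla\hat E(\nabla h)=0$ in $D_1$, with $h=\vartheta_jv_j$ on $\partial D_1$. By uniqueness, $h$ is $O(m)\times O(m)$ invariant and odd under the exchange. So $\nabla h(0)=0$, $h=0$ on $\{s=t\}$, and $h\ge0$ in $\{s>t\}$.

Define $r_*$ by $\vartheta_jr_*^{a_j}=4\kappa_j$, so that $r_*\le\kappa_j^{j^2/2}$. In $\{s>t,\ r_*<r<1\}$ we have $\Phi_j(\vartheta_j\nabla v_j)\ge2\kappa_j$. On these gradients, $\hat E(\cdot,0)=F_j+R$ with $R$ as in \eqref{subR}. The comparison principle gives $h\ge\vartheta_j(v_j-r_*^{1+a_j})$ there. Evaluating at $(s,t)=(2r_*,0)$, we find
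\begin{equation}\label{osc}
\sup_{D_{2r_*}}|\nabla h-\nabla h(0)|\ge2\kappa_j .
\end{equation}

\emph{Localization.} Regard $h$ as a function on $B_1$, and let $w\in W^{1,2}_0(B_1)$ minimize
\[\int_{B_1}\big(\hat E(\nabla w)+K\vartheta_j|w-h\mathbf 1_{B_{1/2}}|\big).\]
Then $|w|\le\vartheta_j$ and $|\dv\nabla\hat E(\nabla w)|\le K\vartheta_j$. Lemma \ref{lem:dead} applies, with $H=K\vartheta_j$, to $|w-h|$ in $B_{1/2}$ and to $|w|$ in $B_1\setminus\overline{B_{1/2}}$. For large $K=K(j,p)$, it follows that $w=h$ in $B_{1/4}$ and $w=0$ near $\partial B_{3/4}$. Let $w_j=w\mathbf 1_{B_{3/4}}$. Interior estimates give $|\nabla w_j|\le C_j\vartheta_j$. We choose $\vartheta_j$ so small that \eqref{subR} applies, $C_j\vartheta_j<\kappa_{j-1}/4$, and $K\vartheta_j\le R_j:=2^{-j-3}$.

\emph{Gluing.} Choose $g\in C^1(\R)$ with $g'\ge0$, with $(g')^{p-1}$ Lipschitz, and with $g'=\mu_j$ within distance $R_j$ of $2^{-j}$. This is possible because $c_j\le2^{-j}$. Set
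\[u(x)=g(x_n)+\sum_{j\ge3}\mu_jR_j\,w_j\big((x-2^{-j}e)/R_j\big).\]
Take $Z=\nabla E_1(\nabla u)$ in the balls $B_{R_j}(2^{-j}e)$, and $Z=\nabla E_1(e)$ elsewhere. Then $u$ is a weak solution with $f\in L^\infty$. By \eqref{osc}, $\nabla u$ changes by at least $c\kappa_j^{1+j/(p-1)}$ over a distance at most $\kappa_j^{j^2/2}$ near $2^{-j}e$. So $u$ is in no class $C^{1,\alpha}$ near the origin.

For $n>n_0$, let $u$ be independent of the extra variables, and replace $|z_n|$ in $G_j$ by $|(z_{n_0},\dots,z_n)|$. The new $G_j$ are still smooth norms, because $\phi_j-\rho\phi_j'\ge0$. \qed

\subsection{Proof of Proposition \ref{prop:astroid}}
In polar coordinates $z=\rho e^{i\vartheta}$, the Legendre transform of the equation is
\[\rho(1+\rho)\phi_{\rho\rho}+\rho\phi_\rho+\phi_{\vartheta\vartheta}=0.\]
The function $\phi=(\rho+\frac32\rho^2)\cos2\vartheta$ is a solution with $\det\nabla^2\phi<0$, and
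\[x=\nabla\phi=(\tfrac32+3\rho)e^{-i\vartheta}-\tfrac12e^{3i\vartheta}.\]
This map is injective in $(\rho,e^{i\vartheta})$ for $\rho\ge0$, because $|\omega^3-\tilde\omega^3|<3|\omega-\tilde\omega|$ for distinct unit complex numbers $\omega,\tilde\omega$. It therefore maps $\{\rho>0\}$ diffeomorphically onto the exterior of the astroid traced at $\rho=0$. There $u=\frac32\rho^2\cos2\vartheta$ solves the equation, with $\nabla u=z$. Extending $u$ by zero gives a $C^1$ function.

On the four arcs of the astroid, the flux $e^{i\vartheta}$ is alternately the outer and the inner unit normal. Let $\psi$ be the intrinsic distance, within the closed region bounded by the astroid, to a pair of opposite cusps. The arcs are concave, and so they are shortest paths. Hence $\psi$ has tangential derivative $\pm1$ on them, with alternating signs. One of the fields $Z=\pm\nabla^\perp\psi$ thus extends the flux to a divergence-free field with $|Z|\le1$ in the facet. So $u$ is a weak solution.

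For $\vartheta=\pi/4+s$ and $\rho=s^2$, the point $x$ is at distance $O(|s|^3)$ from the cusp $2e^{-i\pi/4}$, while $|\nabla u(x)|=s^2$. \qed

\section{Appendix: Standard estimates}
Let $a$ be a measurable, symmetric, uniformly elliptic matrix field on $B_r\subset\R^d$. We use the local maximum principle, the weak Harnack inequality and the De Giorgi--Nash theorem in the form of \cite[Theorems 8.17, 8.18, 8.22]{GTr}. Suppose that $\dv(a\nabla V)\ge-H$ and $V\le M$ in $B_r$, with constants $H,M\ge0$. Let $\omega=|\{V>0\}\cap B_{3r/4}|/|B_r|$. Since $\dv(a\nabla V_+)\ge-H\mathbf 1_{\{V>0\}}$, Caccioppoli's inequality and the local maximum principle give
\begin{gather}
\fint_{B_{7r/8}}|\nabla V_+|^2\le C(M^2r^{-2}+MH),\label{cacc}\\
\sup_{B_{r/2}}V\le CM\omega^{1/2}+CHr^2\omega^{1/(d+1)}.\label{lmp}
\end{gather}

\begin{lemma}\label{lem:visc}
Let $L$ be smooth, with $\nabla^2L\simeq I$ near a compact convex set $\mathcal G$, and let $K$ be Lipschitz with $\nabla K\in\mathcal G$. Assume that $\nabla^2L(\nabla K):\nabla^2K\ge-H$, either a.e.\ with $K$ semiconvex, or in the viscosity sense. Then $\dv\nabla L(\nabla K)\ge-H$ weakly. If also $\nabla\tilde K\in\mathcal G$ and $\dv\nabla L(\nabla\tilde K)\le H$, then $\dv(a\nabla(K-\tilde K))\ge-2H$ for some $a\simeq I$.
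\end{lemma}
\begin{proof}
In the semiconvex case, mollify $K$ and use Fatou's lemma. In the viscosity case, the sup-convolutions $K_l\to K$ are semiconvex, have gradients in $\mathcal G$, and satisfy the inequality a.e. Testing their weak inequality with $\zeta(K_l-K+\|K_l-K\|_\infty)$, for a cutoff $\zeta$, shows that $\nabla K_l\to\nabla K$ in $L^2_{\rm loc}$. So the weak inequality passes to the limit. For the last claim, let $a$ be the mean of $\nabla^2L$ over the segment from $\nabla\tilde K$ to $\nabla K$.
\end{proof}

\begin{lemma}\label{lem:dead}
Let $V$ be continuous, with $0\le V\le M$ and $\dv(a\nabla V)\ge H\mathbf 1_{\{V>0\}}$ in $B_r$. If $M\le cHr^2$, where $c$ depends only on $d$ and the ellipticity of $a$, then $V(0)=0$.
\end{lemma}
\begin{proof}
Testing with a cutoff and using \eqref{cacc} for the subsolution $V$ gives $H\omega\le CM/r^2$. By \eqref{lmp} with zero right side, $V\le M/4$ in $B_{r/2}$ when $c$ is small. Now iterate.
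\end{proof}

\end{document}
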